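\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,mathrsfs,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fl}{\mathscr P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{\textbf{Renewal theorem, spectral gaps and Fourier decay for random
matrix products through a Poincar\'e inequality}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
J.~Li proved that the renewal theorem for Zariski dense random walks on split
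semisimple Lie groups holds with an exponential error term. His proof rests on
a discretized sum-product theorem. We give a short proof that uses no additive
combinatorics. The necessary spectral gap comes from two inequalities for a
twisted H\"older gradient: a covariance bound and a Poincar\'e inequality. The
proof covers all strongly irreducible proximal walks with an exponential moment
and a positive Lyapunov exponent. We also recover Li's spectral gap and Fourier
decay on flag varieties.

\medskip
\noindent\textbf{R\'esum\'e.} Nous donnons une preuve courte, sans estimation
somme-produit, du th\'eor\`eme de renouvellement \`a reste exponentiel de J.~Li.
Elle repose sur une in\'egalit\'e de Poincar\'e pour un gradient h\"old\'erien
tordu.
\end{abstract}

\section{Introduction}

Let $V$ be a Euclidean space of dimension at least $2$ and let $\mu$ be a Borel
probability measure on $\GL(V)$. We write $\mu^n$ for its convolution powers and
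$\Gamma_\mu$ for the semigroup generated by its support. We work under the
classical hypothesis of the theory of random matrix products.
\begin{itemize}
\item[(P)] Some positive power of $\max(\|g\|,\|g^{-1}\|)$ is $\mu$-integrable,
and $\Gamma_\mu$ is strongly irreducible and proximal.
\end{itemize}
Strong irreducibility means that no finite union of proper nonzero subspaces is
invariant. Proximality means that some element has a simple eigenvalue whose
modulus exceeds that of all the others. The Lyapunov exponent is
$\sigma_{V,\mu}=\lim\frac1n\int\log\|g\|\dd\mu^n(g)$.

The main example is the setting of \cite{Li22}. There $G$ is the group of real
points of a connected semisimple group split over $\R$, the measure is Zariski
dense in $G$ with a finite exponential moment, and $V$ is a nontrivial
irreducible algebraic representation. The image of the measure in $\GL(V)$
satisfies (P) by the theorem of Goldsheid and Margulis, and $\sigma_{V,\mu}>0$ by
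the theorem of Furstenberg; see \cite{BQ16}.

\subsection*{Renewal theorem}
For $x=\R v\in\PP V$ put $\sigma(g,x)=\log(\|gv\|/\|v\|)$. The renewal sums of
the cocycle and of the norm are
\[
Rf(x,t)=\sum_{n\ge0}\int f(\sigma(g,x)-t)\dd\mu^n(g),\qquad
R_Pf(t)=\sum_{n\ge0}\int f(\log\|g\|-t)\dd\mu^n(g).
\]
Their study goes back to Kesten \cite{Kes74}. Guivarc'h and Le Page \cite{GL16}
found the limit of $Rf$, Boyer \cite{Boy16} obtained a polynomial rate, and Li
obtained an exponential rate in the example above. The following statement
contains Li's main theorem \cite[Theorem 1.1]{Li22}.

\begin{thm}\label{thm:renewal}
Assume (P) and $\sigma_{V,\mu}>0$. There exist $\epsilon,C>0$ such that for all
$f\in C_c^2(\R)$, $x\in\PP V$ and $t\in\R$,
\[
\Big|Rf(x,t)-\frac1{\sigma_{V,\mu}}\int_{-t}^\infty f(u)\dd u\Big|
\le Ce^{-\epsilon|t|}\int_\R e^{\epsilon|u|}\big(|f(u)|+|f''(u)|\big)\dd u .
\]
The same estimate holds with $R_Pf(t)$ in place of $Rf(x,t)$.
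\end{thm}

\subsection*{Spectral gap}
As in \cite{Li22}, the rate comes from a spectral gap that is uniform in the
frequency. We prove it under (P), and also in a second setting.
\begin{itemize}
\item[(F)] $G$ is the noncompact group of real points of a connected semisimple
$\R$-group, and $\mu$ is a Zariski dense probability measure on $G$ with a finite
exponential moment.
\end{itemize}
In case (P) let $X=\PP V$ and $m=1$. In case (F) let $X=\Fl$ be the flag
variety, and let $\sigma$ be the Iwasawa cocycle, with values in the Cartan
subspace $\mathfrak a\simeq\R^m$. For $z=\varpi+i\theta$ with
$\varpi,\theta\in\R^m$ and $\varpi$ small, the transfer operator is
\[
P_zf(x)=\int e^{z\cdot\sigma(g,x)}f(gx)\dd\mu(g).
\]
It acts on the H\"older space $C^\gamma(X)$, with norm
$|f|_\gamma=\|f\|_\infty+c_\gamma(f)$, where $c_\gamma(f)$ is the H\"older
constant.

\begin{thm}[Spectral gap]\label{thm:gap}
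Assume (P) or (F). For every small enough $\gamma>0$ and every $\theta_0>0$ there
exist $\epsilon,C>0$ and $\rho<1$ such that, for $|\theta|\ge\theta_0$,
$|\varpi|\le\epsilon$, $n\ge0$ and $f\in C^\gamma(X)$,
\[
|P^n_{\varpi+i\theta}f|_\gamma\le C(1+|\theta|)^{2\gamma}\rho^n|f|_\gamma .
\]
\end{thm}

This contains the two spectral gap theorems of \cite{Li22}, where $G$ is split.
Li deduces them from the Fourier decay of the stationary measure. He proves that
decay by extending the method of Bourgain and Dyatlov \cite{BD17}, which requires
a sum-product estimate in $\R^m$ \cite{LiSP} and a non-concentration theorem to
feed it. For uniformly contracting conformal systems one can use instead the
cancellation operators of Dolgopyat \cite{Dol98}, as in Naud \cite{Nau05}. When
the measure is not doubling, this has been done by disintegrating it into
doubling pieces \cite{ARW23,BS23}.

Our proof uses none of these constructions. We define an explicit kernel
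$H(x,x')$ and measure the regularity of $f$ at $x$ by a H\"older constant $Uf(x)$
built from the differences $f(x')-H(x,x')f(x)$. For a fixed $N$ and
$P=P_{i\theta}$ we show that, in $L^2$ of the stationary measure and uniformly in
$|\theta|\ge\theta_0$,
\begin{equation}\label{eq:two}
\|U(P^Nf)\|_2^2\le\tfrac12\|Uf\|_2^2+C\big(\|f\|_2^2-\|P^Nf\|_2^2\big),
\qquad \|f\|_2\le C'\|Uf\|_2 .
\end{equation}
The first inequality is the Cauchy--Schwarz inequality for a covariance. The
second follows from a compactness argument and a stopping time. Together they say
that $P^N$ strictly contracts $\|Uf\|_2^2+C\|f\|_2^2$.

Several ingredients have precedents. Passing through an $L^2$ estimate is
Dolgopyat's idea, and Lemma \ref{lem:nondeg} plays the role of his
non-integrability condition. The integrand of $H$ is the analogue of the kernel
$|x-y|^{i\theta}$ of the fractal uncertainty principle, which Dyatlov and Jin
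\cite{DJ18} treated by Dolgopyat's method. The function $Uf$ is a twisted form of
the metric gradients of Haj\l asz \cite{Haj96}. Adding a derivative term to the
energy to obtain a strict contraction is familiar from hypocoercivity
\cite{Vil09}. Theorem \ref{thm:renewal} is deduced by Fourier inversion, as in
\cite{Boy16,Li22}.

\subsection*{Fourier decay}
Fourier decay is not needed for the two theorems above. We show that it follows
from them, in the form proved in \cite{Li22}. The condition on the phase is
recalled in Definition \ref{def:good}.

\begin{thm}[Fourier decay]\label{thm:fourier}
Let $G$ be the group of real points of a connected reductive group split over
$\R$. Let $\mu$ be Zariski dense in $G$ with a finite exponential moment, and let
$\nu$ be its stationary measure on $\Fl$. For every $\gamma'>0$ there exist
$\epsilon_0,\epsilon_1>0$ with the following property. If $\xi$ is large,
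$\|r\|_\infty\le1$, $c_{\gamma'}(r)\le\xi^{\epsilon_0}$, and the real function
$\varphi\in C^2(\Fl)$ is $(\xi^{\epsilon_0},r)$ good, then
\[
\Big|\int e^{i\xi\varphi}r\dd\nu\Big|\le\xi^{-\epsilon_1}.
\]
\end{thm}

The strategy of deriving Fourier decay from equidistribution of the cocycle is
that of \cite{Li18,ARW23,BKS24}.

\begin{rem}
Because of the compactness argument, our proof does not give explicit exponents.
\end{rem}

\subsection*{Paper organization}
Section \ref{sec:walks} states the classical results that we quote and draws some
elementary consequences. Section \ref{sec:poincare} proves the Poincar\'e
inequality, and Section \ref{sec:proofs} proves the three theorems. For Theorem
\ref{thm:renewal} the reader may take $m=1$, skip everything concerning case (F),
and stop after Section \ref{sec:renewal}.

\subsection*{Notation}
We use the maximum norm on $\R^m$ and $\mathbb C^m$. The letters $C$, $c$ and
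$\rho$ denote positive constants, with $\rho<1$, which may change from line to
line. We write $A\ll B$ for $|A|\le CB$. Constants may depend on $\mu$, $\gamma$
and $\theta_0$, but never on $\theta$, $n$, $f$, or on points of $G$ or $X$. We
often use, for $0<a\le1$ and complex $u,u'$,
\begin{equation}\label{eq:exp}
|e^u-e^{u'}|\le2|u-u'|^a\max(|e^u|,|e^{u'}|).
\end{equation}

\section{Random walks on projective spaces and flag varieties}\label{sec:walks}

\subsection{Representations and distances}
In case (P) put $G=\GL(V)$ and $V_1=V$.

In case (F) we use the following structure theory \cite[Chapter 6]{BQ16}. Let $K$
be a maximal compact subgroup and $P$ a minimal parabolic subgroup, with Lie
algebra $\mathfrak p$. Write $\Fl=G/P$, with base point $\eta_o$. Let
$\alpha_1,\dots,\alpha_m$ be the simple restricted roots and
$N^-=\exp\mathfrak n^-$ the unipotent group opposite to $P$. There are
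irreducible proximal representations $V_1,\dots,V_m$ whose highest weights
$\chi_j$ are positive multiples of the fundamental weights. Let $e_j\in V_j$ be a
unit highest weight vector. The line $\R e_j$ is preserved by $\mathfrak p$ and by
the root spaces $\mathfrak g^{-\alpha_i}$ with $i\neq j$, and
$g\eta_o\mapsto(\R ge_j)_j$ embeds $\Fl$ in $\prod_j\PP V_j$. We choose Euclidean
norms for which $K$ is orthogonal and $\mathfrak a$ is symmetric. Transposition
in all the $V_j$ is then induced by one anti-automorphism $g\mapsto g^\top$ of
$G$. We identify $\mathfrak a$ with $\R^m$ through the $\chi_j$. The semigroup
$\Gamma_\mu$ contains loxodromic elements, and $\mu$ satisfies (P) in each $V_j$.

In both cases a point $x\in X$ determines unit vectors $v_j\in V_j$ up to sign,
and we write $x=(v_j)$. The coordinates of the cocycle and the distances are
\[
\sigma_j(g,x)=\log\|gv_j\|,\qquad d_j(x,x')=\|v_j\wedge v_j'\|,\qquad
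d=\max_jd_j .
\]
The distance $d$ is equivalent to a Riemannian one. Signs can always be chosen so
that $d_j\le\|v_j-v'_j\|\le\sqrt2\,d_j$. Denoting by $\|g\|_j$ the norm in $V_j$,
put
\[
L(g)=\max_j\max(\|g\|_j,\|g^{-1}\|_j)^4,\qquad
q_j(g)=\frac{\|\wedge^2g\|_j}{\|g\|_j^2},\qquad
\beta(g,x)=\max_j\frac{\|g\|_j}{\|gv_j\|}.
\]
The function $L$ is submultiplicative. The element $g$ is $L(g)$-Lipschitz for
each $d_j$. The function $\sigma_j(g,\cdot)$ is bounded by $\log L(g)$ and is
$\sqrt2L(g)$-Lipschitz.

\subsection{Classical results}
The image $\check\mu$ of $\mu$ under transposition satisfies the same hypothesis
as $\mu$. By Furstenberg's theorem, $\mu$ and $\check\mu$ have unique stationary
probability measures $\nu$ and $\check\nu$ on $X$. We write $\|\cdot\|_2$ for the
norm of $L^2(\nu)$.

\begin{prop}\label{prop:classical}
There exists $s\in(0,1]$ such that $M=\int L^s\dd\mu$ is finite and the following
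hold.
\begin{enumerate}
\item[(i)] (Guivarc'h; \cite[Theorem 14.1]{BQ16}.) For every unit vector
$w\in V_j$ we have $\int|\la v_j,w\ra|^{-s}\dd\nu(x)\le C$. The same is true for
$\check\nu$.
\item[(ii)] (Le Page; \cite[Proposition V.2.3]{BL85}.)
$\int d_j(gx,gx')^s\dd\mu^n(g)\le C\rho^nd_j(x,x')^s$.
\item[(iii)] (Le Page; \cite[Sections V.4 and V.5]{BL85}.) In case (P), for small
$\gamma$ and $z$ near $0$, we have $P_z^n=\lambda(z)^n\Pi_z+Q_z^n$ on
$C^\gamma(X)$ for $n\ge1$. Here $\Pi_z$ is a projection, $\|Q_z^n\|\le C\rho^n$,
and $\lambda$ is holomorphic with $\lambda(z)=1+\sigma_{V,\mu}z+O(z^2)$.
\end{enumerate}
\end{prop}

Nothing else about random walks is quoted in the proofs of Theorems
\ref{thm:renewal} and \ref{thm:gap}. \textbf{From now on $0<\gamma\le s/8$.} By
Jensen's inequality, (ii) holds for every exponent in $(0,s]$. In particular
\begin{equation}\label{eq:mixing}
\Big\|P_0^nf-\int f\dd\nu\Big\|_\infty\ll\rho^nc_\gamma(f).
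\end{equation}

The next lemma says that $q_j(g)$ is the typical $d_j$-distance between two points
chosen according to $g_*\nu$.

\begin{lem}\label{lem:size}
For all $g,h\in G$ and all $j$:
\begin{enumerate}
\item[(a)] $d_j(gx,gx')\le q_j(g)\beta(g,x)\beta(g,x')d_j(x,x')$ and
$\int\beta(g,x)^s\dd\nu(x)\ll1$;
\item[(b)] $\iint\big(q_j(g)/d_j(gx,gx')\big)^s\dd\nu(x)\dd\nu(x')\ll1$;
\item[(c)] $q_j(gh)\ge q_j(g)/L(h)$ and
$\int q_j(gh)^{2\gamma}\dd\mu^n(h)\ll\rho^nq_j(g)^{2\gamma}$.
\end{enumerate}
\end{lem}

\begin{proof}
We drop the index $j$. The first inequalities in (a) and (c) follow from the
definitions. Let $w,w'$ be orthonormal right singular vectors for the two largest
singular values of $g$. Then $\|gv\|\ge\|g\|\,|\la v,w\ra|$, so Proposition
\ref{prop:classical}(i) completes (a). Similarly,
\[
\frac{d(gx,gx')}{q(g)}\ge|\la v\wedge v',w\wedge w'\ra|
=\big|\big\la v',\la v,w\ra w'-\la v,w'\ra w\big\ra\big| .
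\]
The vector paired with $v'$ has norm at least $|\la v,w\ra|$. Applying
Proposition \ref{prop:classical}(i) in $x'$ and then in $x$ gives (b).

By (b) and Markov's inequality, and then by (a),
\[
q(gh)^{2\gamma}\ll\iint d(ghx,ghx')^{2\gamma}\dd\nu\dd\nu
\le q(g)^{2\gamma}\iint\big(\beta(g,hx)\beta(g,hx')d(hx,hx')\big)^{2\gamma}
\dd\nu\dd\nu .
\]
Integrate in $h$ and apply H\"older's inequality to the three factors. Since $hx$
and $hx'$ have law $\nu$ and $6\gamma\le s$, part (a) and Proposition
\ref{prop:classical}(ii) give (c).
\end{proof}

\section{A twisted Poincar\'e inequality}\label{sec:poincare}

\subsection{The kernel and the gradient}
Fix $\theta\in\R^m$. We use two rescaled distances,
\[
\Delta(x,x')=\max_j|\theta_j|d_j(x,x'),\qquad
D(x,x')=\max_j(1+|\theta_j|)d_j(x,x'),
\]
so that $\max(\Delta,d)\le D\le\Delta+1$. For $x=(v_j)$, $x'=(v_j')$ and
$y=(w_j)$, define
\[
H(x,x')=\int_X\prod_j
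\left|\frac{\la v_j',w_j\ra}{\la v_j,w_j\ra}\right|^{i\theta_j}\dd\check\nu(y).
\]
Since $\check\nu$ gives no mass to hyperplanes, $H$ is well defined and
continuous. Clearly $|H|\le1$ and $H(x',x)=\overline{H(x,x')}$.

\begin{lem}\label{lem:kernel}
We have $|1-H|\ll\min(1,\Delta)^{2\gamma}$, and for every $n$,
\begin{equation}\label{eq:harmonic}
H(x,x')=\int e^{i\theta\cdot(\sigma(g,x')-\sigma(g,x))}H(gx,gx')\dd\mu^n(g).
\end{equation}
\end{lem}

\begin{proof}
The logarithms of $|\la v_j,w_j\ra|$ and $|\la v'_j,w_j\ra|$ differ by at most
$\sqrt2\,d_j(x,x')$ divided by the smaller of these two numbers. The first claim
therefore follows from \eqref{eq:exp} and Proposition \ref{prop:classical}(i).
For the second, note that
\[
e^{i\theta\cdot(\sigma(g,x')-\sigma(g,x))}H(gx,gx')
=\int\prod_j\left|\frac{\la v_j',g^\top w_j\ra}{\la v_j,g^\top w_j\ra}
\right|^{i\theta_j}\dd\check\nu(y),
\]
and use the stationarity of $\check\nu$.
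\end{proof}

\begin{defi}
The twisted gradient of $f\in C^\gamma(X)$ is the function
\[
Uf(x)=\sup_{x'\ne x}\frac{|f(x')-H(x,x')f(x)|}{D(x,x')^\gamma}.
\]
\end{defi}

It is lower semicontinuous, hence Borel. Put $T=1+|\theta|$. From Lemma
\ref{lem:kernel} and $d\le D\le Td$ we get
\begin{equation}\label{eq:compare}
\|Uf\|_\infty\ll|f|_\gamma,\qquad
c_\gamma(f)\ll T^\gamma\big(\|Uf\|_\infty+\|f\|_\infty\big).
\end{equation}

\subsection{Non-degeneracy of the kernel}
\begin{lem}\label{lem:nondeg}
For every $R\ge1$ there exists $c_R>0$, independent of $\theta$, such that
$|H(x,x')|\le1-c_R$ whenever $1/R\le\Delta(x,x')\le R$.
\end{lem}

\begin{proof}
Choose signs with $\la v_j,v_j'\ra\ge0$. Write $v_j'=v_j+t_ju_j$, where
$t_j=\|v_j'-v_j\|$ and $u_j$ is a unit vector; if $t_j=0$, take $u_j\perp v_j$.
Put $b_j=\theta_jt_j$. Then $H(x,x')=\int e^{i\Psi}\dd\check\nu$, where
\[
\Psi(y)=\sum_jb_j\,\frac{\log|1+t_j\psi_j(y)|}{t_j},\qquad
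\psi_j(y)=\frac{\la u_j,w_j\ra}{\la v_j,w_j\ra},
\]
and the quotient by $t_j$ means $\psi_j(y)$ when $t_j=0$. The parameters lie in
the compact set
\[
1/R\le|b|\le\sqrt2R,\qquad 0\le t_j\le\sqrt2,\qquad \|u_j\|=\|v_j\|=1,\qquad
|\la u_j,v_j\ra|\le1/\sqrt2 .
\]
By dominated convergence the integral is continuous on this set. It is thus
enough to show that, for each value of the parameters, $e^{i\Psi}$ is not
$\check\nu$-almost everywhere constant.

\textbf{Case (P).} A level set of $\psi_1$ lies in a hyperplane, because $u_1$ and
$v_1$ are independent. A level set of $e^{i\Psi}$ therefore lies in a countable
union of hyperplanes, and has measure zero.

\textbf{Case (F).} The function $\Psi$ is analytic on the nonempty Zariski open
set $\Omega$ where all the $\la v_j,w_j\ra$ and $\la v_j+t_ju_j,w_j\ra$ are
nonzero. The support $\Sigma$ of $\check\nu$ is invariant under
$\Gamma_{\check\mu}$, hence Zariski dense in $\Fl$. Suppose that $e^{i\Psi}$ is
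constant on $\Sigma\cap\Omega$.

We first show that $\Psi$ is constant on an open set. We use the standard device
of zooming in at an attracting fixed point (compare \cite{Win15}). Take a
loxodromic element $pkap^{-1}\in\Gamma_{\check\mu}$. Here $\log a$ lies in the
open Weyl chamber and $k\in K$ centralizes $\mathfrak a$. In the chart
$\Theta(Z)=p\exp(Z)\eta_o$, $Z\in\mathfrak n^-$, this element acts by the linear
contraction $\Ad(ka)$. By Zariski density there is $g\in\Gamma_{\check\mu}$ with
$g\Theta(0)\in\Omega$. The function
$\phi(Z)=\Psi(g\Theta(Z))-\Psi(g\Theta(0))$ is analytic near $0$. For
$Z\in\Theta^{-1}\Sigma$, the numbers $\phi(\Ad(ka)^nZ)$ eventually lie in
$2\pi\mathbb Z$ and tend to $0$, so they eventually vanish.

Assume that $\phi$ is not identically zero near $0$. In a basis of root vectors,
every monomial is an eigenfunction of composition with $\Ad(a)$. Let $\lambda$ be
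the largest eigenvalue occurring in the Taylor series of $\phi$, and let
$\phi_0\ne0$ be the polynomial formed by the corresponding terms. Along a sequence
with $k^n\to e$ we have $\lambda^{-n}\phi(\Ad(ka)^nZ)\to\phi_0(Z)$. So $\phi_0$
vanishes on the Zariski dense set $\Theta^{-1}\Sigma$, which is absurd. Hence
$\Psi$ is constant on a nonempty open set.

Now lift all functions to $G$, so that
$\psi_j(g)=\la u_j,ge_j\ra/\la v_j,ge_j\ra$. This function is killed by the left
invariant vector fields in $\mathfrak p$ and in $\mathfrak g^{-\alpha_i}$ for
$i\ne j$. Choose $j$ with $b_j\neq0$. For $Z\in\mathfrak g^{-\alpha_j}$ we have,
on our open set,
\[
0=Z\Psi=b_j(1+t_j\psi_j)^{-1}Z\psi_j .
\]
As $\mathfrak p$ and the $\mathfrak g^{-\alpha_i}$, $1\le i\le m$, generate
$\mathfrak g$, the function $\psi_j$ equals a constant $c$ on an open set. Then
$\la u_j-cv_j,ge_j\ra$ vanishes for all $g\in G$. This contradicts the
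irreducibility of $V_j$.
\end{proof}

\subsection{The inequality}
\begin{prop}\label{prop:poincare}
If $|\theta|\ge\theta_0$, then $\|f\|_2\ll\|Uf\|_2$ for all $f\in C^\gamma(X)$.
\end{prop}

\begin{proof}
For $g\in G$ let $\|\cdot\|_{p,g}$ be the norm of $L^p(g_*\nu)$, and put
$F(g)=\max_j|\theta_j|q_j(g)$. We first prove the inequality for the measures
$g_*\nu$ with $F(g)\asymp1$. We then decompose $\nu$ into such measures, up to an
error that can be absorbed.

\textbf{Step 1: a reverse H\"older inequality.} Suppose that $F(g)\le R$, with
$R\ge1$. Lemma \ref{lem:size}(a) gives $D(gx,gx')\le2R\beta(g,x)\beta(g,x')$. By
the definition of $U$,
\begin{equation}\label{eq:pair}
|f(gx')|\le|H(gx,gx')|\,|f(gx)|+D(gx,gx')^\gamma\,Uf(gx).
\end{equation}
Taking the $L^4(\nu)$ norm in $x'$, we get for every $x$
\begin{equation}\label{eq:base}
\|f\|_{4,g}\le|f(gx)|+C\big(R\beta(g,x)\big)^\gamma\,Uf(gx).
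\end{equation}
By Markov's inequality there is a point $x$ with $\beta(g,x)\ll1$,
$|f(gx)|\le2\|f\|_{2,g}$ and $Uf(gx)\le2\|Uf\|_{2,g}$. Hence
\begin{equation}\label{eq:reverse}
\|f\|_{4,g}\ll\|f\|_{2,g}+R^\gamma\|Uf\|_{2,g}\qquad\text{if }F(g)\le R .
\end{equation}

\textbf{Step 2: the inequality at one scale.} Suppose that $1/R\le F(g)\le1$. By
Lemma \ref{lem:size}(a),(b) and Markov's inequality, there is a pair $(x,x')$ with
\[
\beta(g,x)+\beta(g,x')\ll1,\qquad \Delta(gx,gx')\asymp F(g),\qquad
Uf(gx)+Uf(gx')\ll\|Uf\|_{2,g}.
\]
Lemma \ref{lem:nondeg} bounds $|H(gx,gx')|$ away from $1$ in terms of $R$. Adding
\eqref{eq:pair} to the same inequality with $x$ and $x'$ exchanged gives
$|f(gx)|\le C_R\|Uf\|_{2,g}$. By \eqref{eq:base}, after enlarging $C_R$,
\begin{equation}\label{eq:onescale}
\|f\|^2_{2,g}\le C_R\|Uf\|^2_{2,g}\qquad\text{if }1/R\le F(g)\le1 .
\end{equation}

\textbf{Step 3: stopping the walk.} Let $g_1,g_2,\dots$ be independent with law
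$\mu$, let $(\mathcal F_n)$ be their filtration, and put $S_n=g_1\cdots g_n$. By
stationarity, $\|\phi\|^p_{p,S_n}$ is a bounded martingale for every bounded Borel
function $\phi$. For $k\ge0$ let $\tau_k$ be the first $n\ge0$ with
$F(S_n)\le2^k$, and let $\tau=\tau_0\ge\tau_k$. Lemma \ref{lem:size}(c) gives
\begin{equation}\label{eq:drift}
\PP\big(F(gS_n)>1\big)\ll\rho^nF(g)^{2\gamma},
\end{equation}
so these times are almost surely finite.

The walk may jump far below the level $1$. To control this, consider for $k\ge1$
the event
\[
E_k=\{\tau\ge1,\ 2^{k-1}<L(g_\tau)\le2^k\}.
\]
On $E_k$ we have $F(S_{\tau-1})\le L(g_\tau)F(S_\tau)\le2^k$, so $\tau_k\le\tau-1$.
Hence for some $n\ge0$ we have both $F(S_{\tau_k+n})>1$ and
$L(g_{\tau_k+n+1})>2^{k-1}$. The strong Markov property, \eqref{eq:drift} and the
moment condition give
\[
\PP(E_k\mid\mathcal F_{\tau_k})\ll\sum_{n\ge0}\rho^n2^{2\gamma k}\,2^{-sk}
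\ll2^{-6\gamma k}.
\]
By the Cauchy--Schwarz inequality, optional stopping and \eqref{eq:reverse},
\[
\E\big(\|f\|^2_{2,S_\tau}1_{E_k}\mid\mathcal F_{\tau_k}\big)
\ll2^{-3\gamma k}\|f\|^2_{4,S_{\tau_k}}
\ll2^{-\gamma k}\big(\|f\|^2_{2,S_{\tau_k}}+\|Uf\|^2_{2,S_{\tau_k}}\big).
\]
Take expectations and sum over $k$. We find $k_0$, independent of $\theta$ and
$f$, such that $2^{-k_0}\le\theta_0$ and
\[
\sum_{k>k_0}\E\big(\|f\|^2_{2,S_\tau}1_{E_k}\big)
\le\tfrac12\big(\|f\|_2^2+\|Uf\|_2^2\big).
\]
Outside these events $2^{-k_0}\le F(S_\tau)\le1$. Indeed, either $\tau=0$ and
$F(S_\tau)=|\theta|$, or $F(S_\tau)\ge F(S_{\tau-1})/L(g_\tau)>2^{-k_0}$. So
\eqref{eq:onescale} applies with $R=2^{k_0}$, and
\[
\|f\|_2^2=\E\|f\|^2_{2,S_\tau}
\le C_R\|Uf\|_2^2+\tfrac12\big(\|f\|_2^2+\|Uf\|_2^2\big).
\]
The proposition follows.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{From the Poincar\'e inequality to the spectral gap}
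For $f\in C^\gamma(X)$ we write $f_n=P^n_{i\theta}f$.

\begin{lem}\label{lem:cov}
For every $n$ we have, pointwise on $X$,
\[
(Uf_n)^2\ll\rho^nP_0^n\big((Uf)^2\big)+\big(P_0^n|f|^2-|f_n|^2\big).
\]
\end{lem}

\begin{proof}
Fix $x\ne x'$, let $g$ have law $\mu^n$, and consider the random variables
\[
A=e^{i\theta\cdot\sigma(g,x)}f(gx),\qquad
B=e^{i\theta\cdot(\sigma(g,x')-\sigma(g,x))}H(gx,gx').
\]
The mean of $A$ is $f_n(x)$ and its variance is $P_0^n|f|^2(x)-|f_n(x)|^2$. By
Lemma \ref{lem:kernel}, the mean of $B$ is $H(x,x')$ and its variance is at most
$1-|H(x,x')|^2\ll D(x,x')^{2\gamma}$. We have the identity
\[
f_n(x')-H(x,x')f_n(x)
=\E\Big(e^{i\theta\cdot\sigma(g,x')}\big(f(gx')-H(gx,gx')f(gx)\big)\Big)
+\big(\E(AB)-\E A\,\E B\big).
\]
The square of the modulus of the last term is at most the product of the two
variances. That of the first term is at most
\[
\E\big(D(gx,gx')^{2\gamma}\big)\,\E\big(Uf(gx)^2\big)
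\ll\rho^nD(x,x')^{2\gamma}P_0^n\big((Uf)^2\big)(x),
\]
by Proposition \ref{prop:classical}(ii) applied to each $d_j$. Divide by
$D(x,x')^{2\gamma}$ and take the supremum over $x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
\textbf{Decay in $L^2$.} Integrate Lemma \ref{lem:cov} against $\nu$, with $n=N$
large and fixed. This gives the first inequality of \eqref{eq:two}, with some
constant $C_1$. In terms of $\mathcal E(f)=\|Uf\|_2^2+C_1\|f\|_2^2$, it reads
\[
\mathcal E(f_N)\le\mathcal E(f)-\tfrac12\|Uf\|_2^2 .
\]
Proposition \ref{prop:poincare} gives $\mathcal E(f)\ll\|Uf\|_2^2$, so
$\mathcal E(f_N)\le(1-c)\mathcal E(f)$. Normalize $|f|_\gamma\le1$. Then
$\mathcal E(f)\ll1$ by \eqref{eq:compare}. Since $\|f_n\|_2$ is non-increasing, we
obtain $\|f_n\|_2\ll\rho^n$.

\textbf{Decay in $C^\gamma$.} Lemma \ref{lem:cov} also gives
\begin{equation}\label{eq:sup}
\|Uf_{n+k}\|_\infty\ll\rho^k\|Uf_n\|_\infty+\|f_n\|_\infty .
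\end{equation}
Taking $n=0$ shows that $\|Uf_k\|_\infty\ll1$, and so $c_\gamma(f_k)\ll T^\gamma$
for all $k$. By \eqref{eq:mixing},
\[
|f_{n+k}|\le P_0^k|f_n|\ll\|f_n\|_2+\rho^kT^\gamma .
\]
Taking $|n-k|\le1$ yields $\|f_n\|_\infty\ll T^\gamma\rho^n$, with a new $\rho$.
In the same way \eqref{eq:sup} now yields $\|Uf_n\|_\infty\ll T^\gamma\rho^n$. By
\eqref{eq:compare}, $|f_n|_\gamma\ll T^{2\gamma}\rho^n$. This proves the theorem
for $\varpi=0$ and every $\theta_0$.

\textbf{Leaving the imaginary axis.} Fix $\delta\le\min(\theta_0/2,s/(2m))$. If
$|\Re z|\le\delta$, then \eqref{eq:exp} shows that
$e^{z\cdot\sigma(g,\cdot)}f(g\,\cdot)$ has norm $\ll(1+|z|)^\gamma L(g)^s$ in
$C^\gamma(X)$. Hence $|P_z^nf|_\gamma\ll(1+|z|)^\gamma M^n$. Given
$0<|\varpi|<\delta$, consider
\[
w\longmapsto\ell\big(P^n_{i\theta+w\varpi/|\varpi|}f\big)
\quad\text{on the half-disc }\{|w|\le\delta,\ \Re w\ge0\},
\]
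where $\ell$ is a point evaluation or a H\"older difference quotient. This
holomorphic function is $\ll T^{2\gamma}\rho^n$ on the diameter, by the case
$\varpi=0$ with $\theta_0/2$. It is $\ll T^{2\gamma}M^n$ on the arc. The logarithm
of its modulus is subharmonic, so at $w=|\varpi|$ the function is
$\ll T^{2\gamma}(\rho^{1-\omega}M^\omega)^n$, where $\omega$ is the harmonic
measure of the arc seen from $|\varpi|$. As $\omega\to0$ when $\varpi\to0$, the
theorem follows.
\end{proof}

\subsection{From the spectral gap to the exponential error term}\label{sec:renewal}
We are in case (P), with $\sigma_{V,\mu}>0$. Fix a small $\gamma$. Choose
$\theta_0$ so that Proposition \ref{prop:classical}(iii) holds for
$|z|\le3\theta_0$ and $\lambda(z)\ne1$ for $0<|z|\le3\theta_0$. We treat the two
renewal sums together. Let $A(g)$ be either $\sigma(g,x)$ or $\log\|g\|$, and put
\[
\Phi_n(z)=\int e^{zA(g)}\dd\mu^n(g).
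\]

\begin{lem}\label{lem:laplace}
There exists $\epsilon\in(0,\theta_0)$ such that, for $|\Re z|\le\epsilon$,
\begin{align}
\Phi_n(z)&\ll|z|^{2\gamma}\rho^n&&\text{if }|\Im z|\ge\theta_0,\label{eq:high}\\
\Phi_{n+1}(z)-\lambda(z)\Phi_n(z)&\ll\rho^n&&\text{if }|\Im z|\le2\theta_0.
\label{eq:low}
\end{align}
\end{lem}

\begin{proof}
For the cocycle we have $\Phi_n(z)=P_z^n1(x)$. The two estimates follow from
Theorem \ref{thm:gap} and Proposition \ref{prop:classical}(iii), uniformly in $x$.

For the norm, use the singular value decomposition to write
$g=\|g\|(uw^\top+E)$, with unit vectors $u,w$ such that $Ew=0$ and
$\|E\|=q_1(g)$. Put $x_g=\R u$. For every $h$ we have
$\|hu\|\le\|hg\|/\|g\|\le\|hu\|+\|h\|q_1(g)$, and therefore
\[
0\le\log\|hg\|-\log\|g\|-\sigma(h,x_g)\le L(h)q_1(g).
\]
Let $g$ and $h$ be independent with laws $\mu^k$ and $\mu^l$. Jensen's inequality
gives $\E L(g)^{a}\le M^{ka/s}$ for $0<a\le s$. Using \eqref{eq:exp}, the
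Cauchy--Schwarz inequality and Lemma \ref{lem:size}(c), we get
\[
\Phi_{k+l}(z)-\E\big(\|g\|^zP_z^l1(x_g)\big)
\ll|z|^\gamma\,\E\big(L(h)^{\gamma+\epsilon}\big)\,
\E\big(q_1(g)^\gamma L(g)^\epsilon\big)
\ll|z|^\gamma M^l\rho^kM^{k\epsilon/s}.
\]
Take $l=\lfloor\kappa n\rfloor$ and $k=n-l$, with $\kappa>0$ so small that
$M^l\rho^k$ decays exponentially in $n$. Then take $\epsilon$ so small that
$M^l\rho^kM^{k\epsilon/s}$ and $\rho^lM^{k\epsilon/s}$ both decay exponentially.
Since $\E\|g\|^{\Re z}\le M^{k\epsilon/s}$, the estimate \eqref{eq:high} for the
cocycle at time $l$ gives \eqref{eq:high} for the norm at time $n$. The same
argument with the pairs $(k,l)$ and $(k,l+1)$ gives \eqref{eq:low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:renewal}]
Decrease $\epsilon$ so that the lemma holds on a slightly wider strip and
$|\lambda(-\epsilon)|<1$. Then $\sum_n\Phi_n(-\epsilon)<\infty$ by \eqref{eq:low},
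so $Z(z)=\sum_n\Phi_n(z)$ converges absolutely on the line $\Re z=-\epsilon$. By
\eqref{eq:high} it also converges in the part $|\Im z|\ge\theta_0$ of the strip
$|\Re z|\le\epsilon$, where it is $\ll|z|^{2\gamma}$. In the part
$|\Im z|\le2\theta_0$, the formula
\[
Z(z)=\frac1{1-\lambda(z)}
\Big(1+\sum_{n\ge0}\big(\Phi_{n+1}(z)-\lambda(z)\Phi_n(z)\big)\Big)
\]
holds wherever the original series converges. By \eqref{eq:low} it continues $Z$
meromorphically. The only pole is at $0$. As $\Phi_n(0)=1$ for all $n$, the
residue is $-1/\sigma_{V,\mu}$.

Put $\tilde f(z)=\int e^{-zu}f(u)\dd u$ and
$\|f\|_*=\int e^{\epsilon|u|}(|f|+|f''|)\dd u$. On the strip,
$\tilde f(z)\ll\|f\|_*(1+|z|)^{-2}$. Since $2\gamma<1$, the integrals
\[
I_\pm=\frac1{2\pi i}\int_{\Re z=\pm\epsilon}e^{-zt}\tilde f(z)Z(z)\dd z
\]
satisfy $I_\pm\ll e^{\mp\epsilon t}\|f\|_*$. By Fourier inversion and Fubini's
theorem, the renewal sum equals $I_-$. By the residue theorem,
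$I_-=I_++\sigma_{V,\mu}^{-1}\int_\R f$. For $t\le0$ we use the bound on $I_-$ and
$\int_{-t}^\infty|f|\le e^{-\epsilon|t|}\|f\|_*$. For $t\ge0$ we use the bound on
$I_+$ and $\int_{-\infty}^{-t}|f|\le e^{-\epsilon t}\|f\|_*$.
\end{proof}

\subsection{From the spectral gap to Fourier decay}
The centre of $G$ acts trivially on $\Fl$, so we may replace $G$ by the real
points of its adjoint group. We are then in case (F), with $G$ split. Other
choices of the representations $V_j$, or of the distance $d_K$ below, change the
distances by bounded factors. These are absorbed by decreasing $\epsilon_0$.

Let $Y_j$ span $\mathfrak g^{-\alpha_j}$. For $p\in G$ put
$\partial_j\varphi(p)=\frac{\mathrm d}{\mathrm dt}\big|_{t=0}\,
\varphi(p\exp(tY_j)\eta_o)$. The unipotent radical of $P$ fixes $Y_j$ modulo
$\mathfrak p$. So if $k$ is the $K$-component of $p$ in the Iwasawa decomposition,
then
\begin{equation}\label{eq:derivative}
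\partial_j\varphi(p)=e^{-\alpha_j\sigma(p,\eta_o)}\partial_j\varphi(k).
\end{equation}
For $k\in K$, the number $|\partial_j\varphi(k)|$ depends only on $\eta=k\eta_o$,
and we denote it by $|\partial_j\varphi|(\eta)$. Fix a bi-invariant Riemannian
distance $d_K$ on $K$.

\begin{defi}[\cite{Li22}]\label{def:good}
Let $B>1$, let $J$ be the $1/B$-neighbourhood of $\supp r$, and put
$\mathsf v_j=\sup_{\supp r}|\partial_j\varphi|$. The function $\varphi$ is $(B,r)$
good if:
\begin{enumerate}
\item[(G1)] $|\varphi(\eta)-\varphi(\eta')|\le B\sum_j\mathsf v_jd_j(\eta,\eta')$
for $\eta,\eta'\in J$ with $d(\eta,\eta')\le1/B$;
\item[(G2)] $|\partial_j\varphi|\ge\mathsf v_j/B$ on $\supp r$;
\item[(G3)] $|\partial_j\varphi(k)-\partial_j\varphi(k')|\le B\mathsf v_jd_K(k,k')$
for $k,k'\in K$ above $J$ with $d_K(k,k')\le1/B$;
\item[(G4)] $1/B\le\max_j\mathsf v_j\le B$.
\end{enumerate}
\end{defi}

From now on $B$ is large. Let $\Omega_B$ be the set of $\eta=(v_j)$ with
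$|\la v_j,e_j\ra|\ge1/B$ for all $j$. Such a point is $u\eta_o$ for a unique
$u\in N^-$, and $\|ue_j\|\le B$. The orbit map $u\mapsto(ue_j)_j$ of the unipotent
group $N^-$ is a closed immersion, so its inverse is polynomial and
$L(u)\le B^C$. Write
\[
u=\exp(c_1Y_1)\cdots\exp(c_mY_m)\,u',\qquad u'\in[N^-,N^-].
\]
The component of $ue_j$ of weight $\chi_j-\alpha_j$ is $c_jY_je_j$. Therefore
\[
c_j=c_j(\eta)=\frac{\la v_j,Y_je_j\ra}{\|Y_je_j\|^2\la v_j,e_j\ra}\ll B .
\]
This formula defines $c_j$ on the whole open cell. Proposition
\ref{prop:classical}(i) gives, uniformly in $\ell\in K$ and $b\in\R$,
\begin{equation}\label{eq:frostman}
\nu\{\eta:\ell\eta\notin\Omega_B\}\ll B^{-s},\qquad
\int|c_j(\ell\eta)-b|^{-s}\dd\nu(\eta)\ll1 .
\end{equation}

\begin{lem}\label{lem:linear}
There is a constant $C_0$ with the following property. Let $\varphi$ be $(B,r)$
good, let $p\eta_o\in\supp r$, and let $R\ge\max(B,L(p))$. Let $\log a$ lie in the
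closed Weyl chamber, put $q_j=q_j(a)=e^{-\alpha_j(\log a)}$, and assume that
$q=\max_jq_j\le R^{-C_0}$. Then for $\eta\in\Omega_B$,
\[
\varphi(pa\eta)=\varphi(p\eta_o)+\sum_j\partial_j\varphi(p)q_jc_j(\eta)
+O\Big(R^{C}q\sum_j\mathsf v_jq_j\Big).
\]
\end{lem}

\begin{proof}
Put $p_0=p$ and $p_j=p_{j-1}\exp(q_jc_jY_j)$, so that
$pa\eta=p_m(au'a^{-1})\eta_o$. All the points below lie within $R^Cq$ of
$p\eta_o$, so (G1) and (G3) apply when $C_0$ is large.

Each weight occurring in $u'e_j-e_j$ is $\chi_j-\alpha_j$ minus a nonempty sum of
simple roots. Thus $\|au'a^{-1}e_j-e_j\|\le B^Cq_jq$, and
$d_j(pa\eta,p_m\eta_o)\le R^Cq_jq$. By (G1), we may replace $\varphi(pa\eta)$ by
$\varphi(p_m\eta_o)$ within the stated error. Next,
\[
\varphi(p_j\eta_o)-\varphi(p_{j-1}\eta_o)
=\int_0^{q_jc_j}\partial_j\varphi\big(p_{j-1}\exp(tY_j)\big)\dd t .
\]
Here $p_{j-1}\exp(tY_j)=pp'$ with $p'$ at distance $O(Bq)$ from the identity. If
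$p=kb$ is the Iwasawa decomposition, with $k\in K$, then $pp'=k(bp'b^{-1})b$, and
$bp'b^{-1}$ is within $R^Cq$ of the identity. So the $K$-components and the
$\mathfrak a$-components of $p$ and $pp'$ differ by $O(R^Cq)$. By
\eqref{eq:derivative} and (G3), the integrand is
$\partial_j\varphi(p)+O(R^Cq\,\mathsf v_j)$. Summing over $j$ proves the lemma.
\end{proof}

We need two more classical facts about the Lyapunov vector
$\sigma_\mu\in\mathfrak a$. First, $\omega_j=\alpha_j(\sigma_\mu)>0$ for all $j$
\cite[Corollary 10.15]{BQ16}. Second, for each $\delta>0$, the Cartan projection
of $g$ and the cocycle $\sigma(g,\eta)$ lie within $\delta n$ of $n\sigma_\mu$
outside a set of exponentially small $\mu^n$-measure, uniformly in $\eta$
\cite[Theorems 13.11 and 13.17]{BQ16}.

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
We may assume $\gamma'\le1$. We take $\epsilon$ small in terms of $\mu$ and
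$\gamma'$, and then $\epsilon_0$ small in terms of $\epsilon$. Exponents denoted
by $C$ do not depend on these two choices, while $c$ may. Put $B=\xi^{\epsilon_0}$
and $l=\lfloor\epsilon\log\xi\rfloor$. Let $n$ be the least integer such that
\[
A_j:=\xi\mathsf v_je^{-(n+l)\omega_j}\le B^5\quad\text{for all }j .
\]
By (G4) we have $n\asymp\log\xi$, and $\max_jA_j\asymp B^5$.

\textbf{First step: linearization.} Let $g$ and $h$ be independent with laws
$\mu^n$ and $\mu^l$. Take a measurable Cartan decomposition $g=ka\ell$ and put
$\eta_g=k\eta_o$. By the large deviation estimates and Markov's inequality,
outside an event of probability $O(\xi^{-c})$ we have, for all $j$,
\begin{equation}\label{eq:typical}
|\log q_j(g)+n\omega_j|\le\log B,\qquad
|\alpha_j\sigma(h,\eta_g)-l\omega_j|\le\log B,\qquad L(h)\le\xi^{C\epsilon}.
\end{equation}
When \eqref{eq:typical} holds, $q_j(g)\le\xi^{-1/C}$ and
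$\xi\mathsf v_jq_j(g)\le\xi^{C\epsilon}$. If moreover $\ell\eta\in\Omega_B$, then
$d(hg\eta,h\eta_g)\le\xi^{C\epsilon-1/C}$, and so
$r(hg\eta)=r(h\eta_g)+O(\xi^{-c})$.

Let $\mathcal G$ be the event that \eqref{eq:typical} holds and
$h\eta_g\in\supp r$. We use $\nu=\E\,(hg)_*\nu$, the first bound in
\eqref{eq:frostman}, and Lemma \ref{lem:linear} with $p=hk$ and
$R=\xi^{C\epsilon}$. This gives
\begin{equation}\label{eq:reduction}
\Big|\int e^{i\xi\varphi}r\dd\nu\Big|
\le\E\big(1_{\mathcal G}|I_g(w)|\big)+O(\xi^{-c}),\qquad
I_g(w)=\int_{\ell^{-1}\Omega_B}e^{i\sum_jw_jc_j(\ell\eta)}\dd\nu(\eta),
\end{equation}
where $w_j=\xi q_j(g)\partial_j\varphi(hk)$.

\textbf{Second step: the frequency $w$ is spread out.} Fix $g$. By (G2) and (G3),
the function $\phi_j=\log(|\partial_j\varphi|/\mathsf v_j)$ is $O(B^2)$-Lipschitz
on $\supp r$, with values in $[-\log B,0]$. Extend it to $\Fl$ with the same
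Lipschitz constant; if $\mathsf v_j=0$, put $\phi_j=0$. Define
\[
y_j=\big(\log q_j(g)+n\omega_j\big)-\big(\alpha_j\sigma(h,\eta_g)-l\omega_j\big)
+\phi_j(h\eta_g).
\]
On $\mathcal G$ we have $w_j=\pm A_je^{y_j}$ by \eqref{eq:derivative}, and $y$ lies
in the cube $\mathcal Y=[-3\log B,3\log B]^m$.

For $\zeta\in\R^m$ put $\theta=-\sum_j\zeta_j\alpha_j$, so that
$|\theta|\asymp|\zeta|$. Averaging over $h$ gives
\[
|\E_he^{i\zeta\cdot y}|=\big|P^l_{i\theta}(e^{i\zeta\cdot\phi})(\eta_g)\big|.
\]
Let $\delta=B^{-10}$. By Theorem \ref{thm:gap}, this quantity is $\ll B^C\rho^l$
for $1\le|\zeta|\ll1/\delta$. Bound the indicator function of a cube $Q$ of side
$\delta$ from above by a rescaled Fej\'er kernel. We obtain
\[
\PP_h(y\in Q)\ll\delta^m\int_{|\zeta|\ll1/\delta}|\E_he^{i\zeta\cdot y}|\dd\zeta
\ll\delta^m(1+B^C\rho^l)\ll\delta^m,
\]
because $\epsilon_0$ is small in terms of $\epsilon$.

\textbf{Third step: averaging.} On $\mathcal Y$ we have $A_je^{y_j}\le B^8$, and on
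$\Omega_B$ we have $c_j\ll B$. So for each choice of signs,
$|I_g((\pm A_je^{y_j})_j)|^2$ varies by $O(1/B)$ on a cube of side $\delta$. By the
second step,
\[
\E_h\big(1_{\mathcal G}|I_g(w)|^2\big)\ll\sum_{\text{signs}}\int_{\mathcal Y}
\Big(\big|I_g\big((\pm A_je^{y_j})_j\big)\big|^2+B^{-1}\Big)\dd y .
\]
Choose $j$ with $A_j$ maximal, so that $A_je^{y_j}\gg B^2$ on $\mathcal Y$. Expand
the square as an integral over pairs $(\eta,\eta')$, and put
$b=c_j(\ell\eta)-c_j(\ell\eta')$. An integration by parts gives
\[
\int_{-3\log B}^{3\log B}e^{\pm ibA_je^{y_j}}\dd y_j
\ll\min\big(\log B,(B^2|b|)^{-1}\big)\ll(B^2|b|)^{-s}\log B .
\]
By the second bound in \eqref{eq:frostman},
\[
\E_h\big(1_{\mathcal G}|I_g(w)|^2\big)\ll(\log B)^m\big(B^{-2s}+B^{-1}\big),
\]
uniformly in $g$. Together with \eqref{eq:reduction} and the Cauchy--Schwarz
inequality, this proves the theorem.
\end{proof}

\end{document}
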